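# Invariance of plurigenera fails for smooth families of general type in positive and mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth projective families of threefolds of general type, in equal and in mixed characteristic 2, whose plurigenera $P_m$ jump for every $m\ge2$. Over every discrete valuation ring of positive residue characteristic, we construct a smooth family of minimal varieties of general type in which every plurigenus jumps. We also show that stable reduction fails for smooth canonically polarized varieties over number fields.

## 1. Introduction

Let $R$ be a discrete valuation ring (DVR) with uniformizer $\pi$, residue field $k$ and fraction field $K$. A *smooth family* is a smooth projective $R$-scheme $X$ with geometrically connected fibres. Write $P_m=h^0(\omega^{\otimes m})$.

Siu proved that plurigenera are constant in smooth projective families in characteristic zero [Si1, Si2]. When $k$ has characteristic $p>0$, individual plurigenera can jump [KU, Suh]. The version relevant to canonical models and moduli is asymptotic.

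**Problem.** If the fibres of a smooth family are of general type, is $P_m(X_k)=P_m(X_K)$ for all sufficiently divisible $m$?

### Previous results

- The answer is yes for surfaces, by Egbert and Hacon [EH]. There are also positive results for families of minimal klt threefolds when $p>5$; see [ABL, Br2].
- Brivio [Br1] disproved asymptotic invariance for elliptic surface *pairs* of Kodaira dimension one. That paper explicitly leaves the boundary-free case open.
- Kollár [Ko2, Example 4] disproved it in equal characteristic for dlt threefold *pairs* of log general type. His construction needs a boundary component of coefficient one.
- Kollár [Ko2, Examples 3 and 4] and Posva [Pos] constructed stable degenerations with non-$S_2$ special fibre in equal characteristic. Kollár remarks that his examples with smooth general fibre do not lift to characteristic zero.

To my knowledge, no smooth family without boundary was known to violate asymptotic invariance.

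### New results

**Theorem A.** There are smooth families of threefolds of general type with
$$P_m(X_k)=P_m(X_K)+1\qquad\text{for every }m\ge2$$
over each of the following rings:

1. $R=\overline{\mathbb F}_2[\tau]_{(\tau)}$;
2. the localization of the ring of integers of some number field at a prime above $2$.

By [EH], dimension three is the smallest possible. Products with curves of genus two give examples in every dimension $n\ge3$, with jump $(2m-1)^{n-3}$.

**Theorem B.** Let $R$ be any DVR of residue characteristic $p>0$. There is a smooth family $X$ over $R$ such that $\omega_{X/R}$ is globally generated and big on both fibres, and
$$P_m(X_k)>P_m(X_K)\qquad\text{for every }m\ge1.$$

A *stable model* of a smooth canonically polarized $K$-variety is a normal flat projective model $\mathcal X$ over $R$ such that $K_{\mathcal X}$ is $\mathbb Q$-Cartier and ample, $(\mathcal X,\mathcal X_k)$ is log canonical, and $\mathcal X_k$ is semi-log-canonical. From the last condition we use only that $\mathcal X_k$ is $S_2$.

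**Theorem C.** For every prime $p$ there are a number field $K$, a prime $\mathfrak p\mid p$, and a smooth canonically polarized $K$-variety that has no stable model at any prime above $\mathfrak p$ in any finite extension of $K$.

The dimensions in Theorems B and C grow with $p$.

### Method

The starting point is Patakfalvi's study of base change for the relative canonical sheaf [Pa]. He identifies the obstruction as torsion in the next cohomology of the dualizing complex. He deduces that base change must fail when Cohen–Macaulay $n$-folds acquire a point of depth $n-1$ [Pa, §7]. He produces examples from pencils through the vertex of a cone with prescribed intermediate cohomology [Pa, §§4–6].

For Theorem A we let eight Cohen–Macaulay threefold quotient singularities collide to a point of depth two. The limit is an $\alpha_2$-analogue of Totaro's non-Cohen–Macaulay singularity [To, §5]; compare [Pos]. Patakfalvi's theorem predicts that the canonical sheaf fails base change. A double cover builds this sheaf into a structure sheaf, so that the failure is seen by all $P_m$ with $m\geq 2$. We then resolve the cover simultaneously. Theorems B and C use his cones, and Theorem C uses his pencil with $\pi$ as the parameter. All instances of failure of base change needed below are proved directly.

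Besides standard algebraic geometry, we use Siu's theorem and Poonen's Bertini theorem [Poo]. The latter says that a smooth projective variety over a finite field has smooth hypersurface sections of every sufficiently large degree.

## 2. Threefolds in characteristic two

In this section $k=\overline{\mathbb F}_2$, $R=k[\tau]_{(\tau)}$ and $t=\tau^2$. Fix an integer $d\ge10$.

### 2.1. A vector field

Let $B=(\mathbb P^1_R)^3$, with affine coordinates $x_1,x_2,x_3$, and write $\mathcal O_B(n)=\mathcal O(n,n,n)$. Let $B\to B'=(\mathbb P^1_R)^3$ be the map $x_i\mapsto x_i^2$, and let $H=\mathcal O_{B'}(1,1,1)$. The vector field
$$v=\sum_{i=1}^3(x_i^2+tx_i)\,\partial_{x_i}$$
is regular on $B$, does not vanish where some $x_i=\infty$, and satisfies $v^2=tv$. It is $\mathcal O_{B'}$-linear, so it acts on line bundles pulled back from $B'$. Call a section $f$ *even* if $vf=0$ and *odd* if $vf=tf$.

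**Lemma 2.1.** Let $n\ge0$. On $H^0(B_K,\mathcal O(2n))$,
$$\dim\ker v=\frac{(2n+1)^3+1}{2},\qquad \dim\ker(v+t)=\frac{(2n+1)^3-1}{2}.$$
On $H^0(B_k,\mathcal O(2n))$, both kernels have dimension $\big((2n+1)^3+1\big)/2$.

*Proof.* Over $K$, the products $\prod_i x_i^{j_i}(x_i+t)^{2n-j_i}$ with $0\le j_i\le2n$ form an eigenbasis, with eigenvalues $(j_1+j_2+j_3)t$. There is one more even triple than odd triple.

Over $k$, the operator $x^2\partial_x$ sends $x^{2j-1}$ to $x^{2j}$ and kills even powers. So its kernel modulo its image, on polynomials of degree at most $2n$, is one-dimensional. By the Künneth formula the same holds for $v$. This gives the stated dimension. ∎

### 2.2. A smooth quotient fourfold

We recall how quotients by vector fields work. Let $M$ be smooth over $R$, and let $D$ be a nowhere vanishing relative vector field with $D^2\in\mathcal O_MD$. Locally there is a unit $c$ with $Dc$ a unit. After rescaling $D$ we have $Dc=c$, and hence $D^2=D$. Then
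$$\mathcal O_M=\mathcal O_T\oplus\mathcal O_Tc,\qquad\text{where }\mathcal O_T=\ker D.$$
Thus $M\to T$ is locally a $\mu_2$-torsor, and $T$ is smooth over $R$. The quotient commutes with base change and with passing to a hypersurface defined by an element of $\mathcal O_T$. Moreover:

$(*)$ If $c,c_1,c_2,c_3$ are étale coordinates on $M$ with $c$ a unit, $Dc=c$ and $Dc_i=c_i$, then $c^2,\ c_1/c,\ c_2/c,\ c_3/c$ are étale coordinates on $T$.

Let $\widetilde B\to B$ be the blow-up of the origin, with exceptional divisor $E$. Put $L=\mathcal O_B(2d)$, and let $\mathbb L$ be the total space of $L(-E)$ over $\widetilde B$. Let $w$ be the image of the tautological section under $L(-E)\to L$. Extend $v$ by $v(w)=tw$.

In the chart
$$x_1=s,\qquad x_2=sy,\qquad x_3=sz,\qquad w=su,\tag{1}$$
we have $v=sD$, where
$$D=(s+t)\partial_s+(y^2+y)\partial_y+(z^2+z)\partial_z+u\partial_u,\qquad D^2=D.$$
The other two charts are symmetric. So $v$, divided by a local equation of $E$, vanishes exactly along seven disjoint sections of $\mathbb L$, indexed by $\mathbb P^2(\mathbb F_2)$. Those in chart (1) are given by $s=t$, $u=0$, $y,z\in\mathbb F_2$.

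Let $M\subset\mathbb L$ be the complement of these sections, and let $T$ be the quotient of $M$. It is smooth of relative dimension four. Let $\rho:T\to B'$ be the natural map, and let $E_T$ be the Cartier divisor with local equation $s^2$.

**The toric model.** Over $K$ put
$$\xi_i=\frac{x_i}{x_i+t},\qquad \eta=\frac{w}{\prod_i(x_i+t)^{2d}}.$$
These four functions are odd. Hence $T_K=M_K/\mu_2$, where $\mu_2$ acts on them with weight one.

This description defines a model $T_{\mathbb Z}$ of $T_K$ over $\mathbb Z$, with $\rho$ given by the $\xi_i^2$. The action is free off $E$. Near $E$ it has weights $(1,0,0,0)$ in the coordinates $\xi_1,\xi_2/\xi_1,\xi_3/\xi_1,\eta/\xi_1$. Thus $T_{\mathbb Z}$ is smooth over $\mathbb Z$.

The toric boundary consists of $E_T$, the zero section $\Delta_0$, and the strict transforms $\Delta_i,\Delta_i'$ of $\xi_i=0,\infty$ for $i=1,2,3$. We have $\rho^*H\sim2\sum\Delta_i'$ and
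$$\operatorname{div}(\xi_1\xi_2\xi_3\eta)=\Delta_0+\sum_{i=1}^3\Delta_i+2E_T-(2d+1)\sum_{i=1}^3\Delta_i'.$$
The canonical divisor is minus the sum of the boundary divisors, so
$$K_T\sim E_T-(d+1)\rho^*H\tag{2}$$
on $T_K$ and on every fibre of $T_{\mathbb Z}$. Since $T_k$ is a principal prime divisor of the regular scheme $T$, relation (2) also holds on $T$.

### 2.3. Hypersurfaces and their plurigenera

Call an equation
$$F=w^2+hw+f$$
*admissible* if $h\in H^0(B,L)$ is odd, $f\in H^0(B,L^2)$ is even, and $f(0)=0$. Parity forces $h$ to vanish at the origin and $f$ to vanish there to order at least two. Thus $F/s^2$ defines a hypersurface $V\subset\mathbb L$. It is finite and flat of degree two over $\widetilde B$, with
$$\mathcal O_V=\mathcal O_{\widetilde B}\oplus L^{-1}(E).\tag{3}$$

Suppose $V\subset M$. Then $V$ is the preimage of a divisor $Z\subset T$, with $Z\sim2d\rho^*H-E_T$. The scheme $Z$ is flat over $R$. It is finite over $\operatorname{Bl}_0B'$, hence projective. Its fibres are geometrically connected by (3).

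For $m\ge2$ put $n=m(d-1)$, so that $n\geq d$, and define
$$c_m=\frac{(2n+1)^3+(2n-2d+1)^3}{2}.$$

**Proposition 2.2.** If $F$ is admissible and $V\subset M$, then for all $m\ge2$,
$$h^0(Z_K,\omega^m)=c_m,\qquad h^0(Z_k,\omega^m)=c_m+1.$$
The value $c_m$ also holds for such hypersurfaces in the toric model over any field.

*Proof.* By (2) and adjunction, $\omega_{Z/R}^m\simeq\rho^*H^n|_Z$. On either fibre, the sections of this bundle are the sections of $\mathcal O_B(2n)|_V$ killed by $v$. Here $v$ and $v/s$ have the same kernel, because $s$ is a nonzerodivisor on each fibre of $V$.

Allowing poles along the exceptional divisor $E$ gives no new sections. So by (3), on either fibre,
$$H^0(V,\mathcal O_B(2n)|_V)=H^0(B,\mathcal O(2n))\oplus H^0(B,\mathcal O(2n-2d))\,w.$$
We have $v(f_1+f_2w)=vf_1+\big((v+t)f_2\big)w$. Now apply Lemma 2.1. In the toric model, the same calculation counts even monomials $f_1$ and odd monomials $f_2$. ∎

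### 2.4. Choosing the equation

Choose $\lambda_1,\lambda_2,\lambda_3\in k$ linearly independent over $\mathbb F_2$, and put
$$F_0=w^2+(\lambda_1x_1+\lambda_2x_2+\lambda_3x_3)^2+x_1x_2(x_1+x_2+t).$$
The last term is $(v+t)(x_1x_2)$, so $F_0$ is admissible. At the closed point of each of the seven deleted sections, $F_0/s^2$ is the square of a nontrivial $\mathbb F_2$-combination of the $\lambda_i$. Hence $V\subset M$.

**Lemma 2.3.** For $F=F_0$ the following hold.

(a) The fibre $Z_k$ has exactly three singular points over the origin of $B'_k$. At each of them it has a local equation
$$e^2+ab+\gamma\nu^3\pmod{\mathfrak m^4},\qquad\gamma\in k^\times,\tag{4}$$
where $a,b,e,\nu$ are local parameters of $T_k$.

(b) Each of these points lies on an $R$-section $\sigma$ of $T$ such that the equation of $Z$ belongs to $I_\sigma^2$.

(c) On these three sections, $(x_1^2,x_2^2)$ takes the values $(t^2,0)$, $(t^2,t^2)$, $(0,t^2)$, and $x_3^2\notin\{0,t^2\}$.

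*Proof.* In chart (1) put
$$S=s+t,\quad A=y^2+y,\quad C=z^2+z,\quad U=u+\lambda_2A+\lambda_3C.$$
These are étale coordinates on $M$, and $D$ sends each to itself. Put $\nu=\lambda_1+\lambda_2y^2+\lambda_3z^2$, a function on $T$. Substitution gives
$$G:=F_0/s^2=U^2+SA+\nu^2+ty^2.\tag{5}$$

*Locating the singular points.* On $T_k$ we have $dG=d(U^2+SA)$, and over the origin $S=0$. We use the coordinates $(*)$.

- If $A\ne0$, then $U^2+SA=A^2\big((U/A)^2+S/A\big)$ has nonzero derivative in $S/A$.
- If $A=0$ and $U\ne0$, then $U^2+SA=U^2\big(1+(S/U)(A/U)\big)$ has nonzero derivative in $U^2$.

So a singular point satisfies $A=U=\nu=0$. There is one such point $Q_\varepsilon$ for each value $y=\varepsilon\in\{0,1\}$. Independence of the $\lambda_i$ gives $z\notin\mathbb F_2$ there, so $C(Q_\varepsilon)\ne0$. Exchanging the indices $1$ and $2$ gives $Q_1$ again and one further point.

It remains to examine the direction $(0:0:1)$. With $x_3=s$, $x_1=sy$, $x_2=sz$, the equation on $T_k$ is
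$$u^2+\lambda_3^2+\lambda_1^2y^2+\lambda_2^2z^2+syz(y+z).$$
The point in question is $s=y=z=0$, $u=\lambda_3$. There $u^2+\lambda_3^2$ is a local parameter of $T_k$. The function $y^2$ is a unit times $\big((y^2+y)/u\big)^2$, so it lies in $\mathfrak m^2$, and so does $z^2$. The last term is the product of $s/u$ and $uyz(y+z)$, both in $\mathfrak m$. So this point is smooth.

*The sections.* Near $Q_\varepsilon$ put $a=A/C$, $b=S/C$, $e_0=U/C$. By $(*)$, the functions $C^2,a,b,e_0$ are coordinates on $T$. Also
$$y^2+\varepsilon=\frac{C^2a^2}{y^2+\varepsilon+1}\in(a^2),\qquad C^2=z^4+z^2.$$
Hence $a,b,e_0,\nu$ are coordinates too, and (5) gives
$$G\equiv(\nu+\tau\varepsilon)^2\pmod{(a,b,e_0)^2}.$$
The locus $a=b=e_0=0$ is locally an open subset of the affine line with coordinate $z^2$, and on it $\nu=\lambda_1+\lambda_2\varepsilon+\lambda_3z^2$. So the further equation $\nu=\tau\varepsilon$ defines an $R$-section $\sigma$ with $G\in I_\sigma^2$. On this section $s^2=t^2$, $y^2=\varepsilon$, and $C^2$ is a unit. Together with the symmetric chart, this proves (b) and (c).

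*The local form.* On $T_k$ let $c_0=C(Q_\varepsilon)$. Then $C^2\equiv c_0^2+\nu/\lambda_3$ modulo $\mathfrak m^2$. Therefore
$$\frac{G}{C^2}=e_0^2+ab+\frac{\nu^2}{C^2}\equiv\Big(e_0+\frac{\nu}{c_0}\Big)^2+ab+\frac{\nu^3}{\lambda_3c_0^4}\pmod{\mathfrak m^4}.$$
This is (4). ∎

**Lemma 2.4.** There is an admissible $F$ with $V\subset M$ that satisfies (a)–(c), and for which $Z_k$ has no other singular points.

*Proof.* Put $\theta_i=x_i^2\prod_\sigma\big(x_i^2-x_i^2(\sigma)\big)$, the product being over the three sections. Its reduction modulo $\tau$ is $x_i^8$. Consider
$$F=F_0+\sum_{i=1}^3\theta_i^2\,\big((v+t)f_i+(vh_i)\,w\big),$$
where $f_i,h_i\in k[x_1,x_2,x_3]$ satisfy $x_i^{16}f_i\in H^0(L^2)$ and $x_i^{16}h_i\in H^0(L)$. Every such $F$ is admissible.

After division by $s^2$, the added terms lie in $I_\sigma^2$ for each $\sigma$. On the special fibre they are divisible by $(s^2)^7$, so they lie in $\mathfrak m^7$ at every point over the origin. Thus (a)–(c) and the inclusion $V\subset M$ persist.

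Let $Q\in T_k$ be a closed point not over the origin. Let $\Lambda$ be the corresponding local ring of $B_k$, and let $\mathfrak n$ be the maximal ideal of $\rho(Q)$. On $\Lambda$ the field $v$ is nonvanishing and $v^2=0$. If $vg$ is a unit, then $v(g/vg)=1$, so $v:\Lambda\to\Lambda^v$ is surjective. Near $Q$ the scheme $T_k$ is described by the ring $\Lambda^v[w]$. Hence every element of $\mathcal O_{T_k,Q}/\mathfrak m_Q^2$ has the form $vf+(vh)w$. This class depends only on $f$ and $h$ modulo $\mathfrak n^2\Lambda$.

The ideal $\mathfrak n^2\Lambda$ contains the fourth powers of the three local coordinates. So sections of $\mathcal O(n_1,n_2,n_3)$ surject onto $\Lambda/\mathfrak n^2\Lambda$ when all $n_j\ge3$. Choose $i$ with $x_i(Q)\ne0$, allowing $x_i(Q)=\infty$. Since $2d-16\ge3$, varying $f_i,h_i$ realizes every first-order jet at $Q$.

Being singular at $Q$ therefore imposes five independent affine conditions on $(f_i,h_i)_i$. As $\dim T_k=4$, a general choice is singular at no such $Q$. ∎

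### 2.5. Proof of Theorem A(1)

Take $F$ from Lemma 2.4. Let $\beta:\widetilde T\to T$ be the blow-up of the three sections, with total exceptional divisor $\Gamma$. Define
$$X=\beta^*Z-2\Gamma.$$
By (b), this is an effective Cartier divisor. By (a), its special fibre is the strict transform of $Z_k$. In particular, $X$ is flat and projective over $R$.

One blow-up resolves (4), as for the similar critical points in [Ko1]. Indeed, the exceptional quadric $e^2+ab=0$ is smooth except at its vertex. In the $\nu$-chart at that vertex, the strict transform has linear term $\gamma\nu$. Thus $X_k$ is smooth and connected. By properness, $X$ is a smooth family.

The fibres of $Z$ are hypersurfaces with isolated singularities, so they are normal. Adjunction gives $K_X=\beta^*K_Z+\Gamma|_X$, where $\Gamma|_X$ is effective and exceptional on each fibre. So the fibres of $X$ and $Z$ have the same plurigenera. By Proposition 2.2,
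$$P_m(X_K)=c_m,\qquad P_m(X_k)=c_m+1\qquad(m\ge2).$$
Since $c_m$ grows cubically, both fibres are of general type. ∎

## 3. Proof of Theorem A(2)

We lift the geometric *generic* fibre of the preceding family to characteristic zero, and then use transitivity of specialization. Let $\kappa=\overline K$, and let $W=W(\kappa)$ be its ring of Witt vectors.

**Step 1: the three singular points impose independent conditions.** In the toric model, an admissible equation is $\eta^2+h\eta+f$, with $h$ odd, $f$ even and $f(0)=0$. We claim that the linear map sending $(h,f)$ to the first-order jets of $h\eta+f$ at the three singular points of $Z_\kappa$ is surjective.

By (c), these points lie over three distinct points of $B'_\kappa\setminus\{0\}$, and $\xi_3$ is a unit at each. Let $\mathfrak n_j$ be the maximal ideals of their images, and let $\Lambda_j$ be the corresponding local rings of $B_\kappa$. Near the $j$-th point, $T_\kappa$ is an affine line over the even part of $\Lambda_j$. Its coordinate is $\xi_3$ times the fibre coordinate of $L$. So every jet is represented by $h\eta+f$ for local sections $h$ odd and $f$ even, and it depends only on their classes modulo $\mathfrak n_j^2\Lambda_j$.

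For $n\ge12$, sections of $\mathcal O_B(n)$ vanishing at the origin surject onto $\bigoplus_j\Lambda_j/\mathfrak n_j^2\Lambda_j$. Indeed, degree three in each variable suffices at one point. We then multiply by fourth powers of linear forms vanishing at the other two points, and by a linear form vanishing at the origin, all chosen nonzero at the given point. Taking even or odd parts is exact, so the claim follows.

**Step 2: lifting $X_\kappa$.** Lift the three points to sections of the smooth scheme $T_W=T_{\mathbb Z}\otimes W$. By Step 1 and Nakayama's lemma, the jet map along these sections is surjective over $W$. Lift $F$ to an admissible equation over $W$. Its jets along the sections are divisible by $2$, so we can make them vanish without changing its reduction.

The resulting double cover still misses the seven deleted sections, since it does so on the closed fibre. Its quotient $Z_W\subset T_W$ is finite over $\operatorname{Bl}_0B'_W$. Blowing up the three sections as in §2.5 gives a flat projective lift $X_W$ of $X_\kappa$, which is therefore smooth. By Proposition 2.2 and the adjunction argument of §2.5, its generic fibre has $P_m=c_m$ for $m\ge2$.

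**Step 3: specialization.** For $l\gg0$, the divisor $l(2\rho^*H-E_T)-\Gamma$ is ample on $X$. The same expression defines a divisor on $X_W$. Embed $X\subset\mathbb P^N_R$ by a large multiple with vanishing higher cohomology. The sections defining the embedding of $X_\kappa$ then lift to $X_W$ and embed it in $\mathbb P^N_W$.

Let $\mathcal H$ be the Hilbert scheme over $\mathbb Z$ of smooth, geometrically connected subschemes of $\mathbb P^N$ with this Hilbert polynomial. Let $\mathcal H'$ be the reduced closure of the point given by the generic fibre of $X_W$. It is integral, flat and of finite type over $\mathbb Z$. It contains $[X_K]$, and hence also the closed point $[X_k]$.

Choose a one-dimensional integral closed subscheme of $\mathcal H'$ through $[X_k]$ that dominates $\operatorname{Spec}\mathbb Z$. For example, take a prime of the local ring at $[X_k]$ that is maximal among those not containing $2$. Normalizing and localizing gives a smooth family over a number ring localized at a prime above $2$.

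Its special fibre has $P_m=c_m+1$. By Siu's theorem, plurigenera are constant on the irreducible scheme $\mathcal H'_{\mathbb Q}$, so its generic fibre has $P_m=c_m$. ∎

## 4. Every residue characteristic

Now let $R$ be any DVR of residue characteristic $p>0$. Projective bundles parametrize rank-one quotients. For a vector bundle $\mathcal F$ on a flat projective $R$-scheme, multiplication by $\pi$ gives
$$0\to H^0(\mathcal F)/\pi\to H^0(\mathcal F_k)\to H^1(\mathcal F)[\pi]\to0.$$
This is the global analogue of the obstruction sequence in [Pa, §7]. It shows that
$$\delta(\mathcal F):=h^0(\mathcal F_k)-h^0(\mathcal F_K)=\dim_kH^1(\mathcal F)[\pi]\ge0.\tag{6}$$

Fix a power $q\ge4$ of $p$, and put $r=q+1$ and $N=(q+1)(q+2)/2$. Let $G$ be the Grassmannian of rank-two quotients $\mathcal O^N\to\mathcal Q$ over $R$, with $\mathcal O(1)=\det\mathcal Q$.

**Proposition 4.1.** There is a rank $r$ bundle $\mathcal E$ on $G$ such that $\mathcal E(-1)$ is globally generated, $\det\mathcal E\simeq\omega_G^{-1}$, and $H^1(G,\mathcal E)[\pi]\ne0$.

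The proof uses a Frobenius pullback of a tautological bundle, in the spirit of [LR, To].

*Proof.* On $G_k$ let $\mathcal A\subset\operatorname{Sym}^q\mathcal Q$ be the subbundle spanned by $q$-th powers. It is the pullback of $\mathcal Q$ under the $q$-power Frobenius. Let $\mathcal C$ be the quotient bundle. We claim that
$$H^0(G_k,(\operatorname{Sym}^q\mathcal Q)(1))\to H^0(G_k,\mathcal C(1))\tag{7}$$
is not surjective.

First consider the same map for the Grassmannian $\mathbb P^2$ of rank-two quotients of $k^3$. The sequence $0\to\mathcal O(-1)\to\mathcal O^3\to\mathcal Q\to0$ gives
$$0\to\mathcal O(1-q)\to\mathcal O(1)^3\to\mathcal A(1)\to0,$$
$$0\to\operatorname{Sym}^{q-1}(k^3)\otimes\mathcal O\to\operatorname{Sym}^q(k^3)\otimes\mathcal O(1)\to(\operatorname{Sym}^q\mathcal Q)(1)\to0.$$
The second shows $H^1((\operatorname{Sym}^q\mathcal Q)(1))=0$. So on $\mathbb P^2$ the cokernel of (7) is $H^1(\mathcal A(1))=H^2(\mathcal O(1-q))$, which is nonzero because $q\ge4$.

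Embed this $\mathbb P^2$ in $G_k$ using the projection $k^N\to k^3$. The open subset of $G_k$ where the first three basis vectors generate $\mathcal Q$ retracts onto $\mathbb P^2$, compatibly with $\mathcal Q$. Its complement has codimension two. Hence every section of $\mathcal C(1)$ on $\mathbb P^2$ extends to $G_k$. An extension of a non-liftable section is non-liftable, which proves the claim.

View $\mathcal C$ as a sheaf on $G$ supported on $G_k$, and define
$$\mathcal E=\ker\big(\operatorname{Sym}^q\mathcal Q\to\mathcal C\big)\otimes\mathcal O(1).$$
Locally $\mathcal Q$ has a basis $x,y$ consisting of images of standard basis vectors. There $\mathcal E(-1)$ has the basis
$$x^q,\qquad y^q,\qquad \pi x^iy^{q-i}\quad(0<i<q).$$
These are global sections, so $\mathcal E(-1)$ is locally free and globally generated.

The determinant can be computed on the generic fibre, where its degree is $q(q+1)/2+r=N$. Finally, $H^1(G,\mathcal E)$ contains the cokernel of $H^0(G,(\operatorname{Sym}^q\mathcal Q)(1))\to H^0(\mathcal C(1))$. This cokernel is killed by $\pi$, and it is nonzero because the map factors through (7). ∎

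Put $Y=\mathbb P_G(\mathcal E)$, and from now on let $H=\mathcal O_Y(1)$. Then $Y$ is a smooth family with
$$H\text{ very ample},\qquad K_Y\sim-rH,\qquad H^1(Y_k,H)\ne0.\tag{8}$$
The last assertion holds because $H^1(Y,H)/\pi=H^1(G,\mathcal E)/\pi$ is nonzero and injects into $H^1(Y_k,H)$.

**Proof of Theorem B.** We pass from a cone to a variety of general type by a cyclic cover. This step follows an idea of McKernan described in [Ko2].

Let $P=\mathbb P_G(\mathcal O\oplus\mathcal E)$, with tautological bundle $\zeta$. It resolves the projective cone over $Y$. The bundle $\zeta$ is globally generated and big on both fibres. Since $\det\mathcal E\simeq\omega_G^{-1}$, we have $\omega_P\simeq\zeta^{-(r+1)}$. Let $z\in H^0(P,\zeta)$ be the section given by the summand $\mathcal O$. Its zero divisor is $Y$.

Choose $n\ge2$ and $d\gg0$, both prime to $p$. By Bertini's theorem, or [Poo] if $k$ is finite, there is $f\in H^0(Y,ndH)$ whose divisor is smooth over $R$. View $f$ as a section of $\zeta^{nd}$.

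The divisor $z^{nd}+f=0$ in $P$ is smooth over $R$. Along $z=0$ this follows from the choice of $f$. On the vector bundle $z\ne0$, the equation is $1+f=0$, and its derivative along the Euler field is the unit $-nd$.

Let $\phi:X\to P$ be the cyclic cover of degree $n$ branched along this divisor. It is a smooth family, and
$$\omega_X\simeq\phi^*\zeta^a,\qquad a=(n-1)d-r-1\ge1.$$
So $\omega_X$ is globally generated and big on both fibres.

For $m\ge1$, the bundle $\zeta^{ma}$ is a direct summand of $\phi_*\omega_X^m$. Its direct image on $G$ is $\bigoplus_{j=0}^{ma}\operatorname{Sym}^j\mathcal E$, which has $\mathcal E$ as a direct summand. By (6) and Proposition 4.1,
$$P_m(X_k)-P_m(X_K)\ge\delta(\mathcal E)>0.\qquad∎$$

## 5. Proof of Theorem C

Construct $Y$ as in (8) over $\mathbb Z_{(p)}$. Its special fibre has a smooth hyperplane section over some finite field. So after base change to a suitable localized number ring $R$, there is $g\in H^0(Y,H)$ whose divisor $D$ is smooth over $R$.

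**The pencil.** Now let $P=\mathbb P_Y(\mathcal O\oplus H)$, with tautological class $\zeta$. Let $z\in H^0(\zeta)$ and $s\in H^0(\zeta-H)$ be the two fibre coordinates. The system $|\zeta|$ contracts $E=\{s=0\}$ to the vertex of the cone over $Y$, and it is an embedding elsewhere. We have
$$K_P\sim-(r+1)\zeta+(r-1)E.$$
Following [Pa, §6], with $\pi$ as the parameter, put
$$\mathcal N=\{sg+\pi z=0\}\subset P.$$
This scheme is semistable over $R$, and smooth over $R$ away from $E$. Its special fibre is $E_k\cup P|_{D_k}$. Its generic fibre is isomorphic to $Y_K$, with $\zeta$ restricting to $H$.

Choose $n\ge2$ and $d\gg0$ prime to $p$, and $f\in H^0(Y,ndH)$ cutting out a smooth divisor on $D_k$. The divisor $z^{nd}+s^{nd}f=0$ on $\mathcal N$ misses $E$. Its special fibre is smooth by the argument in §4, so it is smooth over $R$.

Let $\mathcal W\to\mathcal N$ be the corresponding cyclic cover of degree $n$. Then $\mathcal W$ is semistable and
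$$K_{\mathcal W}\sim a\zeta+(r-1)E_{\mathcal W},\qquad a=(n-1)d-r>0,\tag{9}$$
where $E_{\mathcal W}$ is the pullback of $E$. The generic fibre $\mathcal W_K$ is smooth, geometrically connected and canonically polarized. The special fibre is $E_{\mathcal W}\cup W_1$, where $W_1$ is a smooth cyclic cover of $P|_{D_k}$.

**The only candidate for a stable model.** Let $R'$ be a DVR dominating $R$ in a finite extension $K'$ of $K$, with residue field $k'$. Put $\mathcal W'=\mathcal W\otimes R'$. As a base change of a semistable family, $(\mathcal W',\mathcal W'_{k'})$ is toroidal, hence log canonical.

Suppose $\mathcal X$ is a stable model of $\mathcal W_{K'}$ over $R'$. Let $\mathcal U$ be the normalized graph of the birational map $\mathcal W'\dashrightarrow\mathcal X$. All exceptional divisors of its two projections are vertical. By log canonicity, $K_{\mathcal U}+(\mathcal U_{k'})_{\rm red}$ is the pullback of the log canonical divisor of either model plus an effective exceptional divisor. The special fibres are principal. So the canonical rings of $\mathcal W'$ and $\mathcal X$ agree in sufficiently divisible degrees.

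The divisor $E_{\mathcal W}$ is exceptional for the morphism defined by $\zeta$. By (9), $\mathcal X$ is therefore the Stein factorization of that morphism on $\mathcal W'$. In particular, $\zeta$ descends to an ample line bundle on $\mathcal X$, and $\mathcal X_{k'}$ is smooth outside finitely many points.

Since $\mathcal X_{k'}$ is $S_2$ and has dimension at least two, it is normal. The morphism $(W_1)_{k'}\to\mathcal X_{k'}$ is proper and birational, so it preserves spaces of sections of line bundles. Flatness of $\mathcal X$ now gives
$$h^0(W_1,m\zeta)=h^0(\mathcal W_K,m\zeta)\qquad(m\gg0).\tag{10}$$

**The contradiction.** For $m\gg0$, the cyclic cover decomposition and Serre vanishing give
$$h^0(\mathcal W_K,m\zeta)=\sum_{i=0}^{n-1}h^0(Y_k,(m-id)H),\qquad h^0(W_1,m\zeta)=\sum_{i=0}^{n-1}\sum_{j=0}^{m-id}h^0(D_k,jH).$$
Let $e_j$ be the dimension of the kernel of $g:H^1(Y_k,(j-1)H)\to H^1(Y_k,jH)$. The restriction sequence for $D_k$ gives
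$$h^0(D_k,jH)=h^0(Y_k,jH)-h^0(Y_k,(j-1)H)+e_j.$$
Summing, we obtain for $m\gg0$
$$h^0(W_1,m\zeta)-h^0(\mathcal W_K,m\zeta)=n\sum_{j\ge0}e_j.$$
By (8), $H^1(Y_k,H)\ne0$, whereas $H^1(Y_k,jH)=0$ for $j\gg0$. So some $e_j$ is positive, contradicting (10). ∎
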